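\documentclass[reqno,10pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{sublem}{Sublemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\divi}{div}

\title{K\"ahler-Einstein Metrics on Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
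\begin{abstract}
In this paper, every smooth Fano complete intersection of codimension
$s$ whose defining polynomials have degree at least $25s$ is shown to
be K-stable, and hence to carry a K\"ahler-Einstein metric. There is no
condition on the dimension or on the Fano index, and the polynomials
need not be general. In addition, the ambient projective space is shown
to be K-semistable with explicit cone angles along the defining
hypersurfaces.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
In 1983, Futaki \cite{Fut} found a character of the Lie algebra of
holomorphic vector fields which vanishes on every K\"ahler-Einstein
Fano manifold. Bando \cite{Ban} extended it to the higher Chern forms.
Lu \cite{Lu} computed the Futaki invariant of a complete intersection,
and C.-J. Liu \cite{Liu} computed all the Bando-Futaki invariants of a
hypersurface. Smooth complete intersections of high degree have no
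holomorphic vector fields, so such formulas bear on them through their
singular degenerations. This point of view, due to Ding and Tian
\cite{DT}, led to the notion of K-stability \cite{Ti1,Do2}. By the
theorem of Chen, Donaldson and Sun \cite{CDS} and Tian \cite{Ti2}, a
K-stable Fano manifold is K\"ahler-Einstein.

The formulas above cover the degenerations inside the given projective
space, whereas K-stability involves all projective embeddings. It is a
folklore conjecture that every smooth Fano complete intersection, other
than a projective space or a quadric, is K-stable (cf.\ \cite{Zh,CDD}
and \cite[Problem 6]{XZ1}). For hypersurfaces of dimension $n$, Fujita
\cite{Fj1} settled index one. Abban and Zhuang \cite{AZ1,AZ2} settled
index two and index at most $n^{1/3}$. Recently, K. Liu and H. Xu
\cite{LX} treated quartics and all degrees $d\geq n/2$; their paper
also describes the work of Kong-Shen-Zhao-Zhao and Pan-Wu on cubics.
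In higher codimension, the conjecture is known for intersections of two
quadrics \cite{AGP}, for index one and dimension at least ten times the
codimension \cite{Zh}, and for hypersurfaces of index one in quadrics
\cite{Hu}. Campo, DeVleming and Duarte Guerreiro \cite{CDD} proved it
for a general member of every family.

The main result of this paper proves the conjecture, in every
codimension, as soon as the degrees exceed a bound which depends only
on the codimension.

Let $X\subset\CP^{N-1}$ be a smooth complete intersection defined by
homogeneous polynomials $F_1,\dots,F_s$ of degrees $d_1,\dots,d_s$,
where $s\geq1$. Its dimension is $n=N-1-s$. It is Fano if and only if
the index $m=N-\sum d_j$ is positive.

\begin{theorem}\label{main}
Let $X$ be a smooth Fano complete intersection of codimension $s$. If
\begin{equation}\label{hyp}
d_j\geq 25s\qquad\text{for } j=1,\dots,s,
\end{equation}
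then $X$ is K-stable and admits a K\"ahler-Einstein metric.
\end{theorem}

We deduce Theorem \ref{main} from a statement about the ambient space.
Let $D_j$ be the divisor of $F_j$, and set
\begin{equation}\label{coef}
\rho_0=\frac{m}{n+1},\qquad c_j=1-\frac{\rho_0}{d_j},\qquad
\Delta=\sum_{j=1}^s c_jD_j .
\end{equation}
Then $0<\rho_0<1$ and $N-\sum c_jd_j=\rho_0N$.

\begin{theorem}\label{pair}
Given the conditions of Theorem \ref{main}, the pair
$(\CP^{N-1},\Delta)$ is a K-semistable log Fano pair.
\end{theorem}

Here is an outline of the proof. If either theorem fails, then the
polynomial ring has a degeneration $B$ which is K-semistable together
with the limits $f_j$ of the $F_j$. We do not classify such rings. The
constant vector fields of $\C^N$ with the highest pole induce a space
$W$ of commuting derivations of $B$. They span a foliation, and we let
$k$ be the rank of its part which is tangent to all the $f_j$. The aim
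is to prove $k=0$.

The first step uses the smoothness of $X$. It shows that $W$ is
transversal to the relevant $f_j$ outside a small locus. If this locus
has codimension at least $k+2$, a division lemma produces a subsheaf
which destabilizes the tangent sheaf of the cone. The second step
treats the opposite case, in which there is a valuation of small log
discrepancy centered on the locus. By K-semistability, translations
along $W$ cannot lower this log discrepancy by much. So $W$ vanishes to
high order at the valuation, and a count of derivatives contradicts
K-semistability. Once $k=0$, one of the $f_j$ is a free variable of
$B$. The choice \eqref{coef} then gives Theorem \ref{pair}, and a
minimality argument gives Theorem \ref{main}.

Several ingredients have earlier sources. The relation between cone
angles and the degeneration to a cone is from Li and Sun \cite{LS}.
Slope semistability on a limit is also used in \cite{LX}; we rely on the
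version for pairs in \cite{XZ2}. The division lemma is a variant of the
de Rham-Saito lemma \cite{Sa}, and the count of derivatives is in the
spirit of \cite{EKL}. For degenerations inside $\CP^{N-1}$, the
corresponding inequalities are due to Benoist \cite{Be}.

\begin{corollary}\label{cor}
Every smooth complete intersection of positive dimension satisfying
\eqref{hyp}, whether Fano or not, has a K\"ahler-Einstein metric in the
hyperplane class. In the Fano case, its K-energy is proper and it is
asymptotically Chow stable.
\end{corollary}

\begin{remark}
The constant $25$ has not been optimized. We do not prove the conjecture
when some degree is less than $25s$.
\end{remark}

\section{Degenerations of the projective space}
\subsection{Valuations on Cones}\label{prelim}
Let $B=\bigoplus_{t\geq0}B_t$ be the section ring of an ample
$\Q$-Cartier Weil divisor $H$ on a normal projective variety. Assume that
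$B_1\neq0$ and that the canonical module of $B$ is freely generated by
a homogeneous form $\omega$.

By a \emph{valuation} on $B$ we mean a $\Q$-valued valuation $u$ of its
fraction field which is trivial or a multiple of a divisorial valuation,
and which satisfies $u(\sum G_t)=\min u(G_t)$ for $G_t\in B_t$. If
$u=c\cdot\ord_E$, put $A(u)=c(1+\ord_E\omega)$. We have the standard
formula
\begin{equation}\label{jac}
A(u)=\max\, u\left(\frac{\omega}{d\log G_1\wedge\cdots\wedge
d\log G_{\dim B}}\right),
\end{equation}
where $(G_i)$ runs over the transcendence bases of the fraction field.
The maximum is attained whenever the initial forms of the $G_i$ are
algebraically independent.

A basis of $B_t$ is \emph{adapted} to a filtration if every step of the
filtration is spanned by a part of the basis. Any two filtrations have
a common adapted basis. Put
\[
\sigma(u)=\dim B\cdot\lim_{t\to\infty}\frac{1}{t\dim B_t}\sum_G u(G),
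\]
where $G$ runs over a basis of $B_t$ adapted to $u$. The limit exists by
\cite{BJ}.

Let $\Gamma=\sum c_j\divi(f_j)$ be a boundary on $\Proj B$, given by
homogeneous elements $f_j$, such that $(\Proj B,\Gamma)$ is log Fano.
Define $\rho$ by $-K-\Gamma\sim_\Q\rho\,(\dim B)H$. A prime divisor $E$
over $\Proj B$ gives the valuation $u(G)=\ord_E(\divi G)$ on homogeneous
elements. For this $u$, the number $A(u)-\sum c_ju(f_j)$ is the log
discrepancy of $E$, and $\rho\,\sigma(u)$ is its expected vanishing
order. The infimum of their ratio is the stability threshold $\delta$.
Every valuation on $B$ has the form $cu+\lambda\deg$ with $c\geq0$, and
the term $\lambda\deg$ changes both numbers by the same amount. We use
the following known results.

\smallskip
\noindent(K1) \cite{Fj2,Li1}. The pair is K-semistable if and only if
\begin{equation}\label{K}
A(u)-\sum_j c_ju(f_j)\geq\rho\,\sigma(u)
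\quad\text{for every valuation $u$ on $B$.}
\end{equation}

\noindent(K2) \cite[Theorems 1.2 and 1.8]{LXZ}, \cite{BX,BLZ,LWX}. If
the pair is not K-stable, then $\delta\leq1$ is rational and is computed
by a prime divisor. Every such divisor induces a special degeneration,
whose central fiber is K-semistable if $\delta=1$. If $\delta<1$, then
$(\Proj B,\Gamma+\frac{1-\delta}{l}D)$ is K-semistable for sufficiently
divisible $l$ and general $D\in|-l(K+\Gamma)|$.

\smallskip
If $w$ induces a special degeneration, then $\gr_wB$ is the cone over
the central fiber. It is again a ring of the above kind, it is klt and
Gorenstein, and the boundary is given by the initial forms of the $f_j$.
We call its second grading the \emph{weight}. Whenever $\gr_wB$ is
finitely generated, normal and Gorenstein, adjunction on the Rees
algebra shows that its canonical generator has weight $A(w)$.

\smallskip
\noindent(K3) \cite[Theorems 5.8 and B.1]{XZ2}. If the pair is
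K-semistable, then the canonical extension of $\cO$ by the orbifold
cotangent sheaf is slope semistable with respect to $-K-\Gamma$.

\smallskip
We need (K3) in the following form. The dual of the canonical extension
has slope $\rho H^{\dim B-1}$. In codimension one it consists of the
$\C^*$-invariant vector fields on the cone which project to the orbifold
tangent sheaf (cf.\ \cite[Section 2.3]{Li2}). So it contains every such
field that is tangent to $\Gamma$. Let $\mathcal K$ be a graded subsheaf
of rank $k\geq1$ of the tangent sheaf of $\Spec B$ which kills all the
$f_j$. Then $\mathcal K$ descends to a sheaf of slope at most
$\rho H^{\dim B-1}$. Hence
\begin{equation}\label{slope}
\text{a nonzero homogeneous section of $(\wedge^k\mathcal K)^{**}$ has
degree at least $-\rho k$.}
\end{equation}
Here degrees are normalized so that $\partial/\partial x_i$ has degree
$-1$.

\subsection{Translations}\label{transl}
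For the rest of this section, we assume the conditions of Theorem
\ref{main} and fix the following data. Let $S=\C[x_1,\dots,x_N]$. Let
$w$ be a positive rational multiple of the valuation on $S$ given by a
prime divisor over $\CP^{N-1}$. Thus $w\geq0$ on $S$, and $w$ vanishes
on a general linear form. Let $F_0$ be a form of degree $d_0$ with
$w(F_0)=0$, and let $c_0\geq0$ be rational. We assume that
\begin{equation}\label{setup}
\begin{gathered}
\text{$w$ induces a special degeneration of
$(\CP^{N-1},\Delta+c_0\divi F_0)$}\\
\text{with K-semistable central fiber.}
\end{gathered}
\end{equation}
Put $B=\gr_wS$ and $Y=\Spec B$. Let $f_j\in B$ be the initial form of
$F_j$, and $t_j=w(F_j)$. Then \eqref{K} and \eqref{slope} hold on $B$,
with
\[
\rho N=N-\sum_{j=0}^sc_jd_j,\qquad 0<\rho\leq\rho_0<1 .
\]

For a valuation $u$ and a derivation $\partial$, define
\[
\wt_u(\partial)=\inf_{G\neq0}\big(u(\partial G)-u(G)\big).
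\]
The infimum is the same over the ring and over its fraction field.

Let $a$ be the maximum of $-\wt_w(\partial)$ over the constant vector
fields $\partial$ on $\C^N$. It is finite, since $B$ is finitely
generated. It is positive, as one sees from a form of least degree with
$w>0$. Every constant vector field induces a derivation of $B$ of degree
$-1$ and weight $-a$, possibly zero. Let $W\neq0$ be the vector space of
these derivations. They commute, and they kill every element of weight
less than $a$.

For a subspace $W'\subset W$ with basis $\partial_1,\dots,\partial_p$,
let $\deg_{W'}G$ be the largest $|\gamma|$ with $\partial^\gamma G\neq0$.
The next lemma shows that $-\deg_{W'}$ is a valuation. We write
$\sigma(W')=-\sigma(-\deg_{W'})$.

\begin{lemma}\label{thick}
Let $\partial\neq0$ be a homogeneous derivation of $B$ of negative
degree, $u$ a valuation, and $\tau\in\Q$. Then
\[
u'(G)=\min_{i\geq0}\big(u(\partial^iG)-i\tau\big)
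\]
is a valuation. If $\tau>\wt_u(\partial)$, then $\wt_{u'}(\partial)=\tau$
and
\[
A(u')=A(u)-\big(\tau-\wt_u(\partial)\big).
\]
If a derivation $\partial'$ of $B$ commutes with $\partial$, then
$\wt_{u'}(\partial')\geq\wt_u(\partial')$.
\end{lemma}

We call $u'$ the \emph{thickening} of $u$ along $\partial$ to level
$\tau$.

\begin{proof}
The derivation $\partial$ is locally nilpotent, and $u'$ is the
pull-back of a Gauss extension of $u$ by the homomorphism
$\exp(T\partial):B\to B[T]$. So $u'$ is a valuation. The last assertion
and the inequality $\wt_{u'}(\partial)\geq\tau$ are immediate. If
$u(\partial G)-\tau<u(G)$, the minimum defining $u'(G)$ is attained at
some $i\geq1$. Then $u'(\partial G)=u'(G)+\tau$, so
$\wt_{u'}(\partial)=\tau$.

Write the fraction field as $L(z)$, where $L$ is the kernel of
$\partial$ and $\partial z=1$. The valuations $u$ and $u'$ agree on $L$.
Choose $G_1,\dots,G_{N-1}\in L$ with algebraically independent initial
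forms. The flow of $\partial$ preserves $\omega$, because the units of
$B$ are constant and the additive group has no characters. Hence
\[
\omega=\phi\cdot d\log G_1\wedge\cdots\wedge d\log G_{N-1}\wedge dz,
\qquad \phi\in L .
\]
By \eqref{jac},
$A(u)=\max_Gu(\phi G/\partial G)=u(\phi)-\wt_u(\partial)$. The same
formula holds for $u'$, and $u'(\phi)=u(\phi)$.
\end{proof}

It is convenient to average over all degrees at once. The Hilbert series
of $B$ is that of $S$. Given $0<\eps<1$ and a homogeneous basis of $B$,
assign the mass $\eps^N(1-\eps)^t$ to each basis element of degree $t$.
This is a probability measure, and we denote its expectation by $\E$.
The basis is always taken to be adapted to the filtrations, at most two,
which occur under $\E$. Then
\[
\sigma(u)=\lim_{\eps\to0}\E[\eps u].
\]
All limits below are taken as $\eps\to0$. Note that the distribution of
$u$ on an adapted basis stochastically dominates its distribution on any
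other homogeneous basis. We write $x_+=\max(x,0)$.

\begin{lemma}\label{gamma}
\textup{(1)} Let $y_1,\dots,y_p\in B_1$ be a regular sequence. If
$u\geq0$ on $B$ and $u(y_i)\geq1$ for all $i$, then
\[
\sigma(u)\geq p,\qquad \limsup\E[(p-\eps u)_+]\leq0.4\sqrt p .
\]
\textup{(2)} If $W'\subset W$ has dimension $p$, then
\[
\sigma(W')\leq p,\qquad
\limsup\E[(\eps\deg_{W'}-p)_+]\leq0.4\sqrt p .
\]
\end{lemma}

\begin{proof}
Let $Z$ be a sum of $p$ independent geometric variables with ratio
$1-\eps$. Then $\eps Z$ converges, together with its moments, to a Gamma
variable $\Gamma_p$ of mean $p$. By Stirling's inequality,
\[
\E[(\Gamma_p-p)_+]=\E[(p-\Gamma_p)_+]=\frac{p^{p+1}e^{-p}}{p!}
\leq\sqrt{\frac{p}{2\pi}}\leq0.4\sqrt p .
\]
In (1), $B$ is a free graded module over $\C[y_1,\dots,y_p]$. On the
resulting basis of $B$, the function $u$ is at least the degree in the
$y_i$, which has the distribution of $Z$.

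In (2), lift a basis of $W'$ to $p$ constant vector fields. If a form in
$S$ has degree at most $i$ in these $p$ directions, its initial form has
$\deg_{W'}\leq i$. Passing to initial forms preserves the dimension of a
subspace. So $\deg_{W'}$ is stochastically dominated by $Z$.
\end{proof}

The following Lemma says that vector fields which vanish to high order
at a valuation act with small average degree.

\begin{lemma}\label{diff}
Let $W'\subset W$ have dimension $p$. Let $\psi$ be a valuation with
$\wt_\psi(\partial)\geq b>0$ for all $\partial\in W'$. Put
$T=\eps\deg_{W'}$ and $\Psi=\eps\psi$. For every continuous
nondecreasing function $\varphi\geq0$ of at most linear growth,
\begin{equation}\label{ibp}
\E\left[T\,\frac{\varphi(\Psi+\eps b)-\varphi(\Psi)}{\eps}\right]
\leq\E\big[(p-T)\varphi(\Psi)\big].
\end{equation}
In particular, if $\psi\geq0$ on $B$, then
\begin{equation}\label{ibp2}
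b\,\sigma(W')\leq p\,\sigma(\psi).
\end{equation}
\end{lemma}

\begin{proof}
Choose a basis $\partial_1,\dots,\partial_p$ of $W'$. Order
$\mathbb N^p$ first by total degree and then lexicographically. Let
$\gamma(G)$ be the largest $\gamma$ with $\partial^\gamma G\neq0$, so
that $|\gamma(G)|=\deg_{W'}G$. Take a homogeneous basis adapted to
$\gamma$ and $\psi$. The number $\nu(t,\gamma,\lambda)$ of its elements
of degree $t$ with $\gamma(G)=\gamma$ and $\psi(G)\geq\lambda$ is the
dimension of
\[
\frac{\{G\in B_t:\psi(G)\geq\lambda,\ \gamma(G)\leq\gamma\}}
{\{G\in B_t:\psi(G)\geq\lambda,\ \gamma(G)<\gamma\}} .
\]
If $\gamma_i\geq1$, then $\partial_i$ maps this space injectively to the
corresponding space for $(t-1,\gamma-e_i,\lambda+b)$. Hence
\[
\gamma_i\,\nu(t,\gamma,\lambda)\leq
\gamma_i\,\nu(t-1,\gamma-e_i,\lambda+b).
\]
Multiply by $\eps^N(1-\eps)^t$ and sum over $i$, $\gamma$ and $t$. We get
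\[
\E\big[|\gamma|\,\mathbf 1_{\psi\geq\lambda}\big]\leq
(1-\eps)\E\big[(|\gamma|+p)\,\mathbf 1_{\psi\geq\lambda+b}\big].
\]
Taking positive combinations over $\lambda$ gives
\[
\E\big[|\gamma|\,\varphi(\Psi+\eps b)\big]\leq
(1-\eps)\E\big[(|\gamma|+p)\,\varphi(\Psi)\big],
\]
which implies \eqref{ibp}. For \eqref{ibp2}, take $\varphi(x)=x_+$ and
let $\eps\to0$.
\end{proof}

\subsection{Splitting of the Central Fiber}

\begin{lemma}\label{split}
Under the assumption \eqref{setup}, there are an index $j\geq1$ with
$t_j>0$ and a bigraded subalgebra $B'\subset B$ such that $B$ is the
polynomial ring $B'[f_j]$, and $f_i\in B'$ for all $i\neq j$.
\end{lemma}

We divide the proof into three sublemmas. Put
\[
I=\{j\geq1:t_j=0\},\qquad J=\{j\geq1:t_j=a\},\qquad q=|J|.
\]
Let $\mathcal F\subset T_Y$ be the saturation of the subsheaf spanned by
$W$. Let $r\geq1$ be its rank, and put $k=r-q$. Fix a subspace
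$W_0\subset W$ of dimension $r$ which spans $\mathcal F$ at the generic
point. For $j\in J$, let $g_j\in W^*\otimes B$ be the map
$\partial\mapsto\partial f_j$. Let $\fj\subset B$ be the ideal of the
coefficients of $\bigwedge_{j\in J}g_j$.

Let $\fn\neq0$ be the ideal generated by the elements of $B_1$ of weight
zero. Since $w\geq0$, taking the class of weight zero is a ring
homomorphism $S\to B$. So an element of $B_t$ of weight zero lies in
$\fn^t$.

Let $\ell$ be the log canonical threshold of $\fn$ on $Y$, with no
boundary. On a klt variety, the log canonical threshold of an ideal is
at most the codimension of its zero set. Since $B$ is Cohen-Macaulay,
$\fn$ therefore contains a regular sequence of $\lceil\ell\rceil$
elements of $B_1$. The connected group generated by the scalings and the
flows of $W$ preserves $\fn$. An equivariant log resolution gives a
valuation $u\geq0$ on $B$ with
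\begin{equation}\label{lcplace}
u(\fn)=1,\qquad A(u)=\ell,\qquad \wt_u(\partial)\geq0
\quad\text{for }\partial\in W .
\end{equation}
It takes values in $\frac1\mu\mathbb Z$ for some integer $\mu\geq1$. By
Lemma \ref{gamma} and \eqref{K},
\begin{equation}\label{sigmau}
\rho\ell\leq\rho\,\sigma(u)\leq\ell-\sum_{i\in I}c_id_i .
\end{equation}

\begin{sublem}\label{basic}
\textup{(1)} The space $W$ kills $f_j$ for $j\notin J$. For $j\in J$ and
$\partial\in W$, the element $\partial f_j$ lies in $\fn^{d_j-1}$ and is
killed by $W$. Moreover $\fj\neq0$, and
\[
V(\fj)\cap V(f_i:i\in I)\subset V(\fn).
\]
\textup{(2)} We have $q\geq1$, $k\geq0$ and $k/\rho<\sigma(W_0)\leq r$.

\noindent\textup{(3)} If $I\neq\emptyset$, then $\ell-|I|>k+1$.
\end{sublem}

\begin{proof}
Since $c_id_i>d_i-1\geq24s$, \eqref{sigmau} gives
\begin{equation}\label{largeI}
(1-\rho)\ell\geq24s|I| .
\end{equation}
In particular $\ell>|I|$, so $V(f_i:i\in I)$ is not contained in
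$V(\fn)$. Take any point of $V(f_i:i\in I)\setminus V(\fn)$. The weight
zero homomorphism sends it to a point $x\in\C^N\setminus\{0\}$ at which
$F_1,\dots,F_s$ vanish. Since $X$ is smooth, the differentials $dF_j(x)$
are linearly independent. So some first derivative of $F_j$ has $w=0$,
and thus $t_j\leq a$. For $j\in J$, the element $\partial f_j$ is the
weight zero class of the corresponding derivative of $F_j$. Hence the
$g_j$ are independent at the chosen point. This proves (1), and also
$k\geq0$.

Let $\partial_1,\dots,\partial_r$ be a basis of $W_0$. The valuation
$-\deg_{W_0}$ is obtained from the trivial one by thickening along
$\partial_1,\dots,\partial_r$ to level $1$. Before the $i$-th step,
$\partial_i$ has weight $0$. Indeed, it acts nontrivially on the field of
invariants of $\partial_1,\dots,\partial_{i-1}$, and the valuation is
trivial there. By Lemma \ref{thick}, $A(-\deg_{W_0})=-r$. So \eqref{K},
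part (1) and Lemma \ref{gamma} give
\[
r-\sum_{j\in J}c_j\leq\rho\,\sigma(W_0)\leq\rho r .
\]
This proves (2). It also shows that $(1-\rho)r\leq s$. By
\eqref{largeI}, we get $\ell\geq24r|I|$. Since $r\geq k+1$, (3) follows.
\end{proof}

\begin{sublem}\label{depth}
If $k\geq1$, then $\ell\leq k+1$.
\end{sublem}

\begin{proof}
By Sublemma \ref{basic}(3), it is enough to derive a contradiction from
$\ell-|I|>k+1$. Let $\mathcal L=(\wedge^r\mathcal F)^{**}$ and
$Y^\circ=Y\setminus V(\fj)$. We first show that
\begin{equation}\label{vanish}
H^0(Y^\circ,\mathcal L)=H^0(Y,\mathcal L),\qquad
H^i(Y^\circ,\mathcal L)=0\quad\text{for }1\leq i\leq k .
\end{equation}
Since $Y$ is klt, the algebra of reflexive powers of $\mathcal L$ is
finitely generated \cite{BCHM}. Its relative $\Proj$ is a small
$\C^*$-equivariant morphism $\pi:Y'\to Y$. The variety $Y'$ is klt,
$K_{Y'}\sim0$, and the strict transform $\mathcal L'$ of $\mathcal L$ is
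$\Q$-Cartier and $\pi$-ample. By Kawamata-Viehweg vanishing,
$R\pi_*\mathcal L'=\mathcal L$. By \cite[Corollary 5.25]{KM},
$\mathcal L'$ is Cohen-Macaulay.

The ideal $\fn\cO_{Y'}$ has log canonical threshold $\ell$, so its zero
set has codimension at least $\ell$. Every component of
$\pi^{-1}V(\fj)$ is $\C^*$-invariant. It therefore meets the fiber over
the vertex, where the $f_i$ vanish. By Sublemma \ref{basic}(1), its
codimension is at least $\ell-|I|$, and hence at least $k+2$. Thus
\[
H^i_{V(\fj)}(Y,\mathcal L)=H^i_{\pi^{-1}V(\fj)}(Y',\mathcal L')=0
\qquad\text{for }i\leq k+1 .
\]
As $Y$ is affine, this proves \eqref{vanish}.

The exterior product $\wedge^rW\to H^0(Y,\mathcal L)$ is a nonzero
element $P$ of $\wedge^rW^*\otimes H^0(Y,\mathcal L)$, whose
coefficients have degree $-r$. Each $g_j$ factors through $\mathcal F$,
which has rank $r$, so $g_j\wedge P=0$. On $Y^\circ$ the $g_j$ span a
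trivial subbundle $\mathcal M$ of $W^*\otimes\cO$ of rank $q$. Let
$\mathcal Q$ be the quotient bundle. Then
\[
P=\Big(\bigwedge_{j\in J}g_j\Big)\wedge P'
\qquad\text{with}\quad
P'\in H^0(Y^\circ,\wedge^k\mathcal Q\otimes\mathcal L).
\]
Tensor the exact sequence of vector bundles
\[
0\to\mathrm{Sym}^k\mathcal M\to\cdots\to
\mathcal M\otimes\wedge^{k-1}W^*\to\wedge^kW^*\otimes\cO\to
\wedge^k\mathcal Q\to0
\]
with $\mathcal L$. By \eqref{vanish}, $P'$ lifts to
$\wedge^kW^*\otimes H^0(Y,\mathcal L)$. Comparing degrees, we find a
nonzero section of $\mathcal L$ of degree $-r-\sum_{j\in J}(d_j-1)$.

Let $\mathcal K\subset\mathcal F$ be the common kernel of the $df_j$ for
$j\in J$. It has rank $k$, and it kills $f_0,\dots,f_s$. Contracting our
section with $\bigwedge_{j\in J}df_j$ gives a nonzero section of
$(\wedge^k\mathcal K)^{**}$ of degree $-r+q=-k$. Since $\rho<1$, this
contradicts \eqref{slope}.
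\end{proof}

From now on, put
\begin{equation}\label{b}
b=\min_{j\in J}d_j-1\geq25s-1\geq24q .
\end{equation}

\begin{sublem}\label{kzero}
We have $k=0$.
\end{sublem}

\begin{proof}
Suppose that $k\geq1$. By Sublemma \ref{depth}, $\ell\leq k+1\leq r$.

\smallskip
\emph{Step 1: thickening $u$.} Starting from $u_0=u$, we construct
valuations $u_0,u_1,\dots,u_{b\mu}$ with values in $\frac1\mu\mathbb Z$,
such that $\wt_{u_i}\geq i/\mu$ on $W$. Given $u_i$, go once through a
fixed basis of $W$. Whenever a basis element has weight $i/\mu$ for the
current valuation, thicken along it to level $(i+1)/\mu$. The result is
$u_{i+1}$. Let $W^{(i)}$ be the span of the elements used, and let $r_i$
be its dimension. By Lemma \ref{thick} and the definition of thickening,
\begin{equation}\label{step}
A(u_{i+1})=A(u_i)-\frac{r_i}{\mu},\qquad
u_{i+1}\geq u_i-\frac1\mu\deg_{W^{(i)}} .
\end{equation}
Put
\[
\psi=u_{b\mu},\qquad \Theta=\frac1\mu\sum_{i<b\mu}r_i,\qquad
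c=A(\psi)=\ell-\Theta .
\]
We have $\psi(G)\geq\min_\gamma(u(\partial^\gamma G)-b|\gamma|)$. So
$\psi(f_j)\geq0$ for all $j$, by Sublemma \ref{basic}(1). By
\eqref{step}, Lemma \ref{gamma} and \eqref{K},
\begin{equation}\label{mean}
c\leq\sigma(\psi)\leq c/\rho .
\end{equation}
Since $\rho<1$, this forces $c\geq0$, that is, $\Theta\leq\ell$.

\smallskip
\emph{Step 2: $k$ is large.} Let $b_0$ be the minimum of $\wt_u$ on $W$.
Then $r_i\geq1$ whenever $b_0\mu\leq i<b\mu$, because the last field used
at one level has weight exactly equal to the next level. Hence
$b_0\geq b-\Theta\geq b-k-1$. If $b>k+1$, apply \eqref{ibp2} to $u$ and
$W_0$. With Sublemma \ref{basic}(2) and \eqref{sigmau}, we get
\[
(b-k-1)\frac k\rho<(b-k-1)\,\sigma(W_0)\leq r\sigma(u)
\leq\frac{r(k+1)}{\rho}.
\]
Therefore
\[
b<2k+2+q+\frac qk ,
\]
and this is also true if $b\leq k+1$. The right hand side is convex in
$k$, and it is at most $24q$ both for $k=1$ and for $k=11q-1$. By
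\eqref{b}, we conclude that
\begin{equation}\label{klarge}
k\geq11q,\qquad r\geq12q .
\end{equation}

\smallskip
\emph{Step 3: concentration.} Put $\Psi=\eps\psi$ and
$T=\eps\deg_{W_0}$. By \eqref{step}, for every real $x$,
\[
\E\Big[\Big(x-\frac{r_i}\mu-\eps u_{i+1}\Big)_+\Big]\leq
\E[(x-\eps u_i)_+]+\frac1\mu\E[(\eps\deg_{W^{(i)}}-r_i)_+].
\]
Iterate this, starting from $x=\ell$. Lemma \ref{gamma} and the
Cauchy-Schwarz inequality give
\begin{align*}
\limsup\E[(c-\Psi)_+]
&\leq0.4\Big(\sqrt{\lceil\ell\rceil}+\frac1\mu\sum_{i<b\mu}\sqrt{r_i}\Big)\\
&\leq0.4\big(\sqrt r+\sqrt{b\Theta}\big)\leq0.4\sqrt r\,(1+\sqrt b).
\end{align*}
By Sublemma \ref{basic}(2), $(1/\rho-1)k<q$. So \eqref{mean} and
\eqref{klarge} give $\sigma(\psi)-c\leq q(k+1)/k\leq1.1q$. Since
$|\Psi-c|=(\Psi-c)+2(c-\Psi)_+$, we obtain
\begin{equation}\label{M}
\limsup\E[|\Psi-c|]\leq M,\qquad M=0.8\sqrt r\,(1+\sqrt b)+1.1q .
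\end{equation}
Similarly, $(r-T)_+=(r-T)+(T-r)_+$ and $r-\sigma(W_0)<q$. So
\begin{equation}\label{zeta}
\limsup\E[(r-T)_+]\leq\zeta,\qquad \zeta=q+0.4\sqrt r .
\end{equation}

\smallskip
\emph{Step 4: the contradiction.} Apply \eqref{ibp} to $\psi$, $W_0$ and
\[
\varphi(x)=\int_{-\infty}^x\Big(1-\frac{|\lambda-c|}{2M}\Big)_+d\lambda .
\]
We have $0\leq\varphi\leq2M$ and $0\leq\varphi'\leq1$, and $\varphi'$ is
Lipschitz. Hence
\[
b\,\E[T\varphi'(\Psi)]\leq2M\,\E[(r-T)_+]+O(\eps).
\]
On the other hand,
\[
\E[T\varphi'(\Psi)]\geq r\,\E[\varphi'(\Psi)]-\E[(r-T)_+],
\]
and $\liminf\E[\varphi'(\Psi)]\geq\frac12$ by \eqref{M}. With
\eqref{zeta}, we get $b(r/2-\zeta)\leq2M\zeta$. Put
$\kappa=1.6(1+\sqrt b)/b$. The last inequality reads
\[
\frac12\leq\frac\zeta r\Big(1+\frac{2M}{b}\Big)
=\Big(\frac qr+\frac{0.4}{\sqrt r}\Big)\Big(1+\frac{2.2q}{b}\Big)
+\kappa\sqrt q\,\sqrt{\frac qr}+0.4\kappa .
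\]
Since $b\geq24q$, we have
$\kappa\leq\kappa\sqrt q\leq1.6(1+\sqrt{24})/24<0.394$. Since
$r\geq12q$, the right hand side is less than
\[
0.199\cdot1.092+0.394\,(0.289+0.4)<0.49 .
\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{split}]
Choose $j\in J$ with $d_j=b+1$. Then $t_j=a>0$. Since $k=0$, there is a
unique rational section $\xi$ of $\mathcal F$ with
$\xi f_i=\delta_{ij}$ for $i\in J$. It also kills $f_i$ for $i\notin J$.
It is bihomogeneous of degree $-d_j$, and it is regular outside
$V(\fj)$. We show that it is regular along every prime divisor
$Z\subset V(\fj)$.

If such a $Z$ exists, then $\ell\leq1+|I|$ by Sublemma \ref{basic}(1).
So $I=\emptyset$ by Sublemma \ref{basic}(3), and $Z\subset V(\fn)$. Let
$v=\ord_Z$ and $h=v(\fn)\geq1$. Then $A(v)=1$, and $\sigma(v)\geq h$ by
Lemma \ref{gamma}. We claim that
\begin{equation}\label{order}
\wt_v(\partial)\geq bh\qquad\text{for all }\partial\in W .
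\end{equation}
Suppose that $\tau=bh-\wt_v(\partial)\geq1$. Let $v'$ be the thickening
of $v$ along $\partial$ to level $bh$. Then $A(v')=1-\tau$ and
$v'\geq v-\tau\deg_{\C\partial}$, and $v'(f_i)\geq0$ for all $i$. So
\eqref{K} gives
\[
(1-\rho)(1-\tau)\geq\rho\big(\sigma(v)-1\big)
+\rho\tau\big(1-\sigma(\C\partial)\big).
\]
Both terms on the right are nonnegative. Hence $\tau=1$,
$\sigma(v)=h=1$ and $\sigma(\C\partial)=1$. But then
$\wt_v(\partial)=b-1$, and \eqref{ibp2} gives $b-1\leq1$. This
contradicts \eqref{b} and proves \eqref{order}.

Choose $y\in B_1$ of weight zero with $v(y)=h$. Divide the weight zero
classes of $x_1,\dots,x_N$ by $y$. Since $I=\emptyset$, we get a point of
the cone over $X$ with values in $\cO_{Y,Z}$, and its reduction is not
the vertex. By the smoothness of $X$, the elements
$g_i/y^{d_i-1}\in W^*\otimes\cO_{Y,Z}$, $i\in J$, are independent modulo
the maximal ideal. It follows that $y^b\xi$ is an $\cO_{Y,Z}$-linear
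combination of elements of $W$. By \eqref{order}, $\xi$ preserves
$\cO_{Y,Z}$.

Since $B$ is normal, $\xi$ is a derivation of $B$. It has negative
degree, so it is locally nilpotent, and $\xi f_j=1$. Therefore
$B=B'[f_j]$ with $B'=\ker\xi$.
\end{proof}

\section{K-semistability of the ambient pair}

\begin{proof}[Proof of Theorem \ref{pair}]
By Lemma \ref{klt} in the Appendix, $(\CP^{N-1},\Delta)$ is a log Fano
pair. Suppose that its threshold $\delta$ is less than $1$. By (K2),
$\delta$ is computed by a prime divisor. Let $w$ be the corresponding
valuation on $S$. Take a general form $F_0$ of sufficiently divisible
degree $d_0$, and define $c_0$ by $c_0d_0=(1-\delta)\rho_0N$. Then
$w(F_0)=0$, and $(\CP^{N-1},\Delta+c_0\divi F_0)$ is K-semistable by
(K2). For this pair $\rho=\delta\rho_0$, and $w$ gives equality in
\eqref{K}. So \eqref{setup} holds, again by (K2).

By Lemma \ref{split}, $B=B'[f_j]$. Let $u(G)$ be minus the degree of $G$
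as a polynomial in $f_j$. Then $A(u)=-1$, $\sigma(u)=-1/d_j$ and
$u(f_i)=-\delta_{ij}$. Now \eqref{K} on $B$ gives
\[
-\frac{\rho_0}{d_j}=-1+c_j\geq-\frac{\delta\rho_0}{d_j}.
\]
Hence $\delta\geq1$, which is a contradiction.
\end{proof}

\section{K-stability of complete intersections}
Let $R=S/(F_1,\dots,F_s)$. Suppose that a prime divisor over $X$ induces
a special degeneration, and let $v$ be the corresponding valuation on
$R$. We extend $v$ to $S$ with the weights of the $F_j$ as small as
possible.

\begin{lemma}\label{extend}
There is a valuation $w$ on $S$, which is a positive multiple of the one
given by a prime divisor over $\CP^{N-1}$, with the following
properties. Put $t_j=w(F_j)$. Then
\begin{equation}\label{ext}
A(w)=A(v)+\sum_{j=1}^st_j,\qquad
\sigma(w)=\sigma(v)+\sum_{j=1}^s\frac{t_j}{d_j},
\end{equation}
and $\gr_wS$ has no splitting as in Lemma \ref{split}.
\end{lemma}

\begin{proof}
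Choose bihomogeneous generators $\bar y_i$ of $\gr_vR$ of positive
degrees, with weights $a_i\geq0$. Choose finitely many bihomogeneous
generators $P_l$ of the ideal of their relations, with weights
$\lambda_l$. For $t\in\mathbb R_{\geq0}^s$, give a monomial
$y^\beta F^\alpha$ the weight $\sum a_i\beta_i+\sum t_j\alpha_j$. Call
$t$ \emph{admissible} if there are forms $y_i\in S$, whose images in $R$
have initial forms $\bar y_i$, and homogeneous identities
\begin{equation}\label{rel}
P_l(y)=Q_l(y,F_1,\dots,F_s)\qquad\text{in }S,
\end{equation}
such that every monomial $y^\beta F^\alpha$ of $Q_l$ has weight at least
$\lambda_l$, with strict inequality if $\alpha=0$.

Any such lifts $y_i$, together with the $F_j$, generate $S$. So $t$ is
admissible when all the $t_j$ are large. Only finitely many monomials
can occur in \eqref{rel}. Hence the admissible set is a finite union of
closed rational polyhedra. Choose a rational admissible $t$ which
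minimizes $\sum t_j$.

Filter $S$ by the spans of the monomials in $y$ and $F$ of weight at
least $\lambda$. Let $B$ be the graded ring, and let $f_j$ be the class
of $F_j$ in weight $t_j$. By \eqref{rel}, $B/(f_1,\dots,f_s)$ is a
quotient of $\gr_vR$. The Hilbert series of $B$ is that of $S$, which
equals that of $\gr_vR$ divided by $\prod(1-z^{d_j})$. It follows that
$B$ is free over the polynomial ring $\C[f_1,\dots,f_s]$, and that
$B/(f_1,\dots,f_s)=\gr_vR$. Since $\gr_vR$ is a normal Gorenstein
domain, so is $B$. Thus the filtration comes from a valuation $w$ with
$w(F_j)=t_j$. It is nontrivial and nonnegative, and it vanishes on a
general linear form. Adjunction for the regular sequence $f_1,\dots,f_s$
gives the first formula in \eqref{ext}, and freeness gives the second.

Suppose that $B=B'[f_j]$ as in Lemma \ref{split}, with $t_j>0$. Then
$\gr_vR=B'/(f_i:i\neq j)$. Choose new lifts $y_i$ whose initial forms
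lie in $B'$ and map to $\bar y_i$. These initial forms and the $f_i$,
$i\neq j$, generate $B'$. The class of $P_l(y)$ in weight $\lambda_l$
lies in the ideal $(f_i:i\neq j)$ of $B'$. So we obtain identities
\eqref{rel} in which every monomial involving $F_j$ has weight strictly
greater than $\lambda_l$. Then $t$ remains admissible when $t_j$ is
slightly decreased. This contradicts its minimality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $X$ is not K-stable. We have $-K_X\sim\rho_0(n+1)H$ and
$\dim R=n+1$. By (K2), there is a prime divisor over $X$ which induces a
special degeneration and whose valuation $v$ satisfies
$A(v)\leq\rho_0\sigma(v)$. Let $w$ be given by Lemma \ref{extend}. Since
$1-c_j=\rho_0/d_j$, \eqref{ext} gives
\[
A(w)-\sum_{j=1}^sc_jt_j-\rho_0\sigma(w)=A(v)-\rho_0\sigma(v)\leq0 .
\]
By Theorem \ref{pair}, the left hand side is zero. By (K2), $w$ satisfies
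\eqref{setup} with $c_0=0$ and $F_0=1$. So $\gr_wS$ splits by Lemma
\ref{split}, contrary to Lemma \ref{extend}. Hence $X$ is K-stable. It
admits a K\"ahler-Einstein metric by \cite{CDS,Ti2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $m\leq0$, the metric exists by the theorems of Aubin \cite{Au} and
Yau \cite{Ya}. If $m>0$, it exists by Theorem \ref{main}, and $X$ has no
nonzero holomorphic vector fields. The K-energy is then proper by
\cite{Ti1}, and $X$ is asymptotically Chow stable by \cite{Do1}.
\end{proof}

\begin{example}
Let $X\subset\CP^{n+2}$ be any smooth complete intersection of two
hypersurfaces of degrees $d_1,d_2\geq50$. For every $n\geq d_1+d_2-2$,
it is a K\"ahler-Einstein Fano manifold of index $n+3-d_1-d_2$.
\end{example}

\section{Appendix}
The hypersurfaces $D_j$ may be singular away from $X$. The following
Lemma shows that these singularities are harmless. The argument is a
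variant of one in \cite{dFEM}.

\begin{lemma}\label{klt}
The pair $(\CP^{N-1},\Delta)$ is klt.
\end{lemma}

\begin{proof}
Otherwise, choose a minimal subset $J'\subset\{1,\dots,s\}$ such that
$\Delta'=\sum_{j\in J'}c_jD_j$ is not klt. By minimality, its non-klt
locus $\Sigma$ lies in $\bigcap_{j\in J'}D_j$. Near $X$, the divisor
$\Delta'$ has simple normal crossings and coefficients less than $1$.
So $\Sigma\cap X=\emptyset$, and therefore $\dim\Sigma<s-|J'|$. The
codimension $e$ of $\Sigma$ satisfies
\[
e\geq N-(s-|J'|)>\sum_{j\in J'}d_j>\deg\Delta' .
\]
On a general linear subspace $\Lambda$ of dimension $e$, the multiplier
ideal $\mathcal J$ of $\Delta'|_\Lambda$ defines a nonempty finite
scheme. By Nadel vanishing, $H^1(\Lambda,\mathcal J(-1))=0$. So
$H^0(\Lambda,\cO(-1))=0$ surjects onto
$H^0(\Lambda,(\cO/\mathcal J)(-1))\neq0$, which is absurd.
\end{proof}

\end{document}
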